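\documentclass{amsart}
\usepackage{amsmath,amssymb,hyperref}
\newcommand\R{\mathbb R}\newcommand\Z{\mathbb Z}\newcommand\T{\mathbb T}
\newcommand\E{\mathbb E}\newcommand\Sph{\mathbb S}
\newcommand\YY{\mathcal Y}\newcommand\ZZ{\mathcal Z}\newcommand\TT{\mathcal T}
\newcommand\DD{\mathcal D}\newcommand\GG{\mathcal G}\newcommand\RR{\mathsf R}
\newcommand\eps{\varepsilon}
\newcommand\bom{\bar\omega}
\newcommand\rls{\rho_{\mathrm{LS}}}\newcommand\rp{\rho_{\mathrm P}}
\newcommand{\nn}[1]{[\![#1]\!]}
\DeclareMathOperator{\Ent}{Ent}\DeclareMathOperator{\Var}{Var}
\DeclareMathOperator{\dv}{div}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\theoremstyle{definition}\newtheorem{defin}[theo]{Definition}
\theoremstyle{remark}\newtheorem{rems}[theo]{Remarks}
\numberwithin{equation}{section}

\begin{document}

\title[Volume-independent entropy decay]{Volume-independent entropy decay for Fokker--Planck equations under H\"ormander's condition}
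\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
This paper has two parts.

(1) We study Fokker--Planck equations for many particles with local interactions, a compact one-particle phase space, a Gibbs equilibrium and a degenerate noise. We assume only a local form of H\"ormander's condition, with any number of commutators. We prove that the relative entropy then decays at a rate at least proportional to the logarithmic Sobolev constant of the equilibrium, with a factor independent of the number $N$ of particles. Conversely, decay which is uniform in $N$ forces a uniform logarithmic Sobolev inequality. When that inequality holds, every initial law reaches equilibrium in time $O(\log N)$. The key point is that regularity of the square root of the density can be transferred along commutators with the drift by using the contraction of the Hellinger distance.

(2) We apply this to a kinetic Fokker--Planck equation for interacting particles on the torus and to the classical Heisenberg model, with thermostats of arbitrarily small density. In both cases the rate is independent of the volume whenever it is so for the reversible dynamics with noise in every variable.
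\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The problem at hand}
Mischler and Mouhot \cite{MM}, building on \cite{GMM}, prove exponential decay for the kinetic Fokker--Planck semigroup in large spaces such as weighted $L^1$. Their method needs two inputs. One is a hypocoercive estimate in a reference Hilbert space. The other is a regularisation property, which they compare with H\"ormander's commutator condition \cite{Ho}. For a system of $N$ particles the regularisation constants deteriorate with $N$, and a reference estimate uniform in $N$ is known only for special commutator structures. This leads to the following question.

\smallskip
\emph{Is H\"ormander's condition enough to turn a functional inequality for the equilibrium into exponential relaxation, from arbitrary initial data and at a rate independent of the number of particles?}
\smallskip

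For reversible elliptic dynamics of compact spins, uniform relaxation is governed by the logarithmic Sobolev inequality, by the theory of Stroock and Zegarli\'nski \cite{SZ1,SZ2}. For degenerate dynamics the results known to us are of three kinds.

The methods of hypocoercivity \cite{He,V,DMS,AAMN} can give dimension-free rates, also in entropy \cite{V,Lu1,LL}. They use commutators of the noise with the drift only, and they require either a closure property of these commutators or noise on all the velocities. Chains with thermostats at their ends are treated in \cite{Me,Lu2}, for an anharmonicity which vanishes as $N\to\infty$.

Under the full bracket condition, regularity is controlled by the dissipation, both in $L^2$ \cite{Ho} and in terms of the Fisher information \cite{BBP}. The constants depend on the dimension.

Finally, infinite systems of hypoelliptic diffusions are studied in \cite{DKZ,KOZ,Za}. There every site carries noise, the one-site fields have a special Lie algebra structure, and ergodicity is obtained when the one-site dissipation dominates the interaction.

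We answer the question positively when the one-particle phase space is compact. The interaction need not be small, the brackets need not close, and most particles may feel no noise at all.

\subsection{The abstract result}\label{sec:setting}
Let $M$ be a compact connected Riemannian manifold without boundary. Let $\Lambda$ be a finite connected graph with degrees at most $\Gamma\ge2$ and graph distance $|x-y|$. We write $z=(z_x)_{x\in\Lambda}\in M^\Lambda$, and $dz$ for the normalised volume. The gradient and the Laplacian in $z_x$ are $\nabla_x$ and $\Delta_x$.

A function or a vector field is \emph{local at $x$}, with range $R$ and bounds $(b_l)_{l\ge0}$, if it is the lift of a function or vector field on $M^{\{y:|y-x|\le R\}}$ whose $C^l$ norm is at most $b_l$ for every $l$. We are given, with a common range and common bounds:
\begin{itemize}
\item an energy $H=\sum_xH_x$ with $H_x$ local at $x$, and the probability measure $\mu\propto e^{-H}dz$;
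\item a drift $X_0=\sum_xB_x$ with $B_x$ local at $x$, such that $\dv(e^{-H}X_0)=0$;
\item noise fields $X_j$, $j\ge1$, each attached to a site at which it is local, with at most $n_0$ of them per site. A site may carry none.
\end{itemize}
The adjoint of $X_j$ in $L^2(\mu)$ is $X_j^*=-X_j+c_j$, where $c_j=X_jH-\dv X_j$ is local. We consider the Fokker--Planck equation
\begin{equation}\label{eq:FP}
\partial_tf=Lf:=X_0f-\sum_{j\ge1}X_j^*X_jf,\qquad f_t=P_tf .
\end{equation}
It governs the density with respect to $\mu$ of the diffusion with generator $L^*$. We denote by $\nu_t$ the law at time $t$ of this diffusion with initial law $\nu$.

Given $r\ge0$, let $\YY_0(x)$ be the set of noise fields attached to sites within distance $r$ of $x$, and let
\[
\YY_{i+1}(x):=\YY_i(x)\cup\{[Y,X_j]:\ Y\in\YY_i(x),\ j\ge0\}.
\]
Our only further assumption is the parabolic H\"ormander condition, in a local and uniform form.
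\begin{itemize}
\item[\textbf{(H)}] There are $k,r,K$ such that, for all $x\in\Lambda$ and all smooth $\varphi$,
\[
|\nabla_x\varphi|\le K\sum_{Y\in\YY_k(x)}|Y\varphi|\qquad\text{pointwise on }M^\Lambda .
\]
\end{itemize}
A constant is \emph{structural} if it depends only on $M,\Gamma,R,(b_l),n_0,k,r,K$. In particular it does not depend on $\Lambda$.

Let $\Ent f=\int f\log(f/\int f\,d\mu)\,d\mu$, let $\Var$ be the variance under $\mu$, and let $\Ent(\nu|\mu)$ be the relative entropy. We denote by $\rls$ and $\rp$ the largest constants in
\[
\rls\Ent f\le\sum_x\int|\nabla_x\sqrt f|^2d\mu,\qquad
\rp\Var\varphi\le\sum_x\int|\nabla_x\varphi|^2d\mu .
\]

\begin{theo}[Decay under the bracket condition]\label{th:main}
Assume \textup{\textbf{(H)}}. There are structural constants $c,C>0$ such that:
\begin{itemize}
\item[\bf(i)] $\Ent(P_tf)\le e^{1-c\rls t}\Ent f$ for all $f\ge0$ and $t\ge0$;
\item[\bf(ii)] $\Var(P_t\varphi)\le e^{1-c\rp t}\Var\varphi$ for all $\varphi\in L^2(\mu)$ and $t\ge0$;
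\item[\bf(iii)] $\Ent(\nu_t|\mu)\le C|\Lambda|\,e^{-c\rls t}$ for every probability measure $\nu$ and all $t\ge1$.
\end{itemize}
The following converse holds without \textup{\textbf{(H)}}, with constants independent of $k,r,K$.
\begin{itemize}
\item[\bf(iv)] If $\Ent(P_Tf)\le\frac12\Ent f$ for all $f$, then $\rls\ge ce^{-CT}$, and every site is within distance $C(1+T)$ of a site carrying noise. The same is true with $\Var$ and $\rp$.
\end{itemize}
\end{theo}

\begin{rems}\leavevmode
\begin{itemize}
\item[\bf(a)] Consider a family of systems satisfying \textbf{(H)} with the same structural data. By \textbf{(i)} and \textbf{(iv)}, \emph{uniform exponential decay of the entropy is equivalent to a uniform logarithmic Sobolev inequality}. Likewise, uniform decay in $L^2$ is equivalent to a uniform Poincar\'e inequality.
\item[\bf(b)] By \textbf{(iii)} and Pinsker's inequality, the mixing time in total variation is at most $C\rls^{-1}\log(2|\Lambda|)$.
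\item[\bf(c)] The theorem holds at every temperature, including when $\rls$ or $\rp$ tends to zero with the volume. The linear dependence in \textbf{(ii)} cannot be improved in this generality, since $L=-\sum_x\nabla_x^*\nabla_x$ has spectral gap $\rp$. The constant $c$ is constructive but very small.
\item[\bf(d)] We do not cover unbounded velocities, and so not the Gaussian friction of \cite{MM}. Some restriction of this kind is needed: strongly pinned oscillator chains satisfy the bracket condition and may have no spectral gap \cite{HM}.
\end{itemize}
\end{rems}

The same data make sense on $\Lambda=\Z^d$, where they define a Feller diffusion $(Z_t)$ on $M^{\Z^d}$ by the standard construction of \cite{HS}.

\begin{cor}[Infinite systems]\label{cor:inf}
Let $\Lambda=\Z^d$. Assume \textup{\textbf{(H)}}, and that $\dv B_x=B_xH$ for every $x$. Assume that, for some boundary conditions, the Gibbs measures $\mu_n$ in the cubes $[-n,n]^d$ satisfy $\inf_n\rls(\mu_n)>0$. Then $(Z_t)$ has a unique invariant probability measure $\mu_\infty$, and $\mu_n\to\mu_\infty$. Moreover there is $c>0$ such that, for every smooth $g$ depending on finitely many sites,
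\[
\sup_z|\E_zg(Z_t)-\mu_\infty(g)|\le C_g\,e^{-ct}.
\]
\end{cor}

\subsection{The main PDE results}
In the two models below the noise acts only on a set $\TT\subset\Lambda$ of thermostatted sites.

\smallskip\noindent\emph{(a) Kinetic Fokker--Planck equation.} Particle $x$ has a position $q_x\in\T^m$ and a velocity $v_x\in\Sph^{m-1}$, with $m\ge2$. The energy is
\[
H=\sum_x\Psi(q_x)+\sum_{\{x,y\}\text{ edge}}W(q_y-q_x),
\]
with $\Psi,W$ smooth and $W$ even. Let $\pi_x$ be the orthogonal projection onto $v_x^\perp$. The density $F=fe^{-H}$ solves
\begin{equation}\label{eq:kin}
\partial_tF+\sum_x\Big[v_x\cdot\nabla_{q_x}F-\frac1{m-1}\dv_{v_x}\big(F\,\pi_x\nabla_{q_x}H\big)\Big]=\sum_{x\in\TT}\Delta_{v_x}F .
\end{equation}
The one-particle equation is the fibre lay-down model, see \cite{DKMS}. We assume that for some $l$, and at every $q\in\T^m$,
\begin{equation}\label{eq:ND}
\operatorname{span}\{\partial^\gamma\nabla W(q):1\le|\gamma|\le l\}=\R^m .
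\end{equation}
This holds for $W=-\sum_i\cos q^i$, and for every real-analytic $W$ which is not invariant under a line of translations.

\smallskip\noindent\emph{(b) Heisenberg model.} The spins are $S_x\in\Sph^2$, and
\[
H=-\beta\sum_{\{x,y\}\text{ edge}}J_{xy}S_x\cdot S_y,\qquad J_0^{-1}\le|J_{xy}|\le J_0 .
\]
Let $\RR_x(a):=(a\times S_x)\cdot\nabla_x$ and $F_x:=\sum_{y\sim x}J_{xy}S_y$. The spins precess deterministically, and those in $\TT$ are also subject to damping and noise:
\begin{equation}\label{eq:LL}
\partial_tf=\sum_x\RR_x(F_x)f+\sum_{x\in\TT}\big(\Delta_xf-\nabla_xH\cdot\nabla_xf\big).
\end{equation}
We call the couplings \emph{separated} if $|J_{xy}-J_{xy'}|\ge J_0^{-1}$ whenever $y\neq y'$ are two neighbours of $x$.

\begin{theo}\label{th:pde}
Fix an integer $\ell$, as large as one wishes. Condition \textup{\textbf{(H)}}, and hence the conclusions of Theorem~\ref{th:main}, hold with constants independent of $\Lambda$ and $\TT$ in the following cases:
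\begin{itemize}
\item[\bf(1)] for \eqref{eq:kin} and for \eqref{eq:LL}, when $\Lambda$ is a box in $\Z^d$ and every site is within distance $\ell$ of a pair of adjacent slices $\Lambda\cap\{x_1\in\{i,i+1\}\}$ contained in $\TT$;
\item[\bf(2)] for \eqref{eq:LL} on any graph, when the couplings are separated and every site is within distance $\ell$ of $\TT$.
\end{itemize}
In particular, consider a sequence of Heisenberg models with separated couplings and fixed $\Gamma,\beta,J_0$. The entropy decays exponentially with uniform constants if and only if $\rls$ is bounded below and $\max_x\operatorname{dist}(x,\TT)$ is bounded above along the sequence.
\end{theo}

The constant $\rls$ is known to be bounded below in dimension one at all temperatures \cite{Ze}, and in any dimension under the Dobrushin--Shlosman mixing condition \cite{SZ1}. For the Heisenberg model it is bounded below when the spectrum of $(\beta J_{xy})$ lies in an interval of fixed length less than $3$ \cite{BB}. In these regimes, thermostats of arbitrarily small density give a volume-independent rate.

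\smallskip
The proof of Theorem~\ref{th:main} rests on four ingredients.
\begin{itemize}
\item We measure the regularity of $\sqrt{f_t}$ along each field separately, as H\"ormander does for $f$ in \cite{Ho}. Commutators with the noise are then handled by conjugating with a flow.
\item For commutators with the drift we use neither duality nor the flow of $X_0$, both of which involve all the particles at once. We evolve a smooth approximation of $\sqrt{f_t}$ for a short time and use the contraction of the Hellinger distance. This is the main new step. The derivatives of the approximation are controlled by a Fisher information computation of the type found in \cite{V,KOZ}.
\item Distant sites enter only through their regularity at geometrically smaller scales. The errors can therefore be summed over the graph and absorbed.
\item We bound the entropy by a sum of one-site entropies. The decay then follows from an inequality integrated in time, as in \cite{AAMN}.
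\end{itemize}

\subsection{Plan of the paper}
Section~\ref{sec:reg} bounds the regularity of $\sqrt{f_t}$ by the entropy dissipation. Section~\ref{sec:decay} proves Theorem~\ref{th:main} and Corollary~\ref{cor:inf}. Section~\ref{sec:models} proves Theorem~\ref{th:pde}.

\section{Transfer of regularity along commutators}\label{sec:reg}

\subsection{Notations and definitions}
The norm $\|\cdot\|$ and the product $\langle\cdot,\cdot\rangle$ are those of $L^2(\mu)$. From now on ``local'' allows any structural range and bounds, ``bounded'' means bounded by a structural constant, and $\lesssim$ hides such a constant. We use the following consequences of locality.
\begin{itemize}
\item If $Y$ is local at $x$, so are $[Y,X_j]$ for all $j\ge0$, and only boundedly many of them are non-zero.
\item The flow $e^{sY}$ of a local field changes $\mu$ by a bounded factor for $|s|\le1$.
\item The conditional law of boundedly many coordinates, given the others, has a density bounded above and below.
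\end{itemize}
The semigroup $P_t$ is Markov and preserves $\mu$. It preserves smooth positive functions, being given by a smooth stochastic flow. We fix vector fields $E_i$ on $M$ with $\sum_i(E_iu)^2=|\nabla u|^2$, for instance the projections of the coordinate vectors in an isometric embedding. Their copies at the site $y$ are $E_{y,i}$.

Let $\theta\in(0,1/\Gamma]$. It will be fixed in Section~\ref{sec:sub}, and until then constants may depend on it. Set
\[
\|\nabla\varphi\|_x^2:=\sum_y\theta^{2|x-y|}\|\nabla_y\varphi\|^2,
\]
so that $\|Y\varphi\|\lesssim\|\nabla\varphi\|_x$ when $Y$ is local at $x$.

\begin{defin}
For a vector field $Y$, a site $y$ and $\delta\in(0,1]$, we set
\[
\kappa_Y(\delta;h):=\inf_\varphi\big(\|h-\varphi\|+\delta\|Y\varphi\|\big),\qquad
\omega_y(\delta;h):=\inf_\varphi\big(\|h-\varphi\|+\delta\|\nabla_y\varphi\|\big),
\]
where $\varphi$ runs over smooth functions. We also set
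\[
\bom_x(\delta;h):=\sum_y\omega_y(\delta\theta^{|x-y|};h).
\]
\end{defin}

These are seminorms in $h$, non-decreasing in $\delta$. Splitting $h=(h-\varphi)+\varphi$ gives, for $Y$ local,
\begin{equation}\label{eq:flow}
\|h\circ e^{sY}-h\|\lesssim\kappa_Y(\delta;h),\qquad|s|\le\delta .
\end{equation}
The measure $\mu$ is comparable to the product of $dz_y$ and of its marginal on the other sites. The spectral theorem for $\Delta_y$ therefore gives
\begin{equation}\label{eq:spec}
\begin{gathered}
\omega_y(\delta;h)\asymp\big\|\min\big(1,\delta\sqrt{-\Delta_y}\big)h\big\|,\\
\|h-e^{\delta^2\Delta_y}h\|+\delta\|\nabla_ye^{\delta^2\Delta_y}h\|\lesssim\omega_y(\delta;h).
\end{gathered}
\end{equation}

\subsection{Simultaneous regularisation}

\begin{lem}\label{lem:reg}
Let $Y_1,\dots,Y_p$ be boundedly many fields local at $x$, and let $\delta^2\le\sigma\le1$. For every smooth $h>0$ there is a smooth $\varphi>0$ such that
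\[
\|h-\varphi\|+\delta\sum_i\|Y_i\varphi\|+\sigma\|\nabla\varphi\|_x\lesssim\sum_i\kappa_{Y_i}(\delta;h)+\bom_x(\sigma;h).
\]
\end{lem}

\begin{proof}
\emph{Step 1. Smoothing in all the variables.} Let $\sigma_y=\sigma\theta^{|x-y|}$, $Q_y=e^{\sigma_y^2\Delta_y}$ and $\psi_0=(\prod_yQ_y)h$. Since $\Delta_ye^{-H}\lesssim e^{-H}$, Jensen's inequality gives $\|Q_yg\|\le e^{C\sigma_y^2}\|g\|$. A sphere of radius $n$ has at most $\Gamma^n$ sites, so $\sum_y\sigma_y^2\le2$. Hence every product of distinct $Q_y$ has bounded norm.

The $Q_y$ commute with each other, and $Q_{y'}$ commutes with $\nabla_y$ for $y'\ne y$. Thus
\[
\|h-\psi_0\|\lesssim\sum_y\|h-Q_yh\|,\qquad\|\nabla_y\psi_0\|\lesssim\|\nabla_yQ_yh\|.
\]
By \eqref{eq:spec}, $\|h-\psi_0\|+\sigma\|\nabla\psi_0\|_x\lesssim\bom_x(\sigma;h)$.

\emph{Step 2. Smoothing along the fields.} Define successively
\[
\psi_i=\frac1\delta\int_0^\delta\psi_{i-1}\circ e^{sY_i}\,ds,\qquad i=1,\dots,p .
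\]
We have $\delta Y_i\psi_i=\psi_{i-1}\circ e^{\delta Y_i}-\psi_{i-1}$. So by \eqref{eq:flow},
\[
\|\psi_i-\psi_{i-1}\|+\delta\|Y_i\psi_i\|\lesssim\kappa_{Y_i}(\delta;\psi_{i-1})\le\kappa_{Y_i}(\delta;h)+\|h-\psi_{i-1}\|.
\]
The flow of $Y_i$ involves only a bounded ball around $x$, whence $\|\nabla\psi_i\|_x\lesssim\|\nabla\psi_{i-1}\|_x$. For $0\le s\le\delta$ it pushes $Y_l$ forward to $Y_l+O(\delta)$, with an error whose components lie in a bounded ball. Hence
\[
\delta\|Y_l\psi_i\|\lesssim\delta\|Y_l\psi_{i-1}\|+\delta^2\|\nabla\psi_{i-1}\|_x .
\]
Since $\delta^2\le\sigma$, induction on $i$ shows that $\varphi=\psi_p$ has the required properties.
\end{proof}

\subsection{Propagation of derivatives}
For smooth $\varphi>0$ we write $\varphi_s:=(P_s\varphi^2)^{1/2}$. The triangle inequality in $L^2$ of the transition probability gives $|\varphi_s-\psi_s|^2\le P_s(\varphi-\psi)^2$. Integrating, we obtain the contraction of the Hellinger distance:
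\begin{equation}\label{eq:hell}
\|\varphi_s-\psi_s\|\le\|\varphi-\psi\| .
\end{equation}

\begin{lem}\label{lem:fisher}
Let $V=V_s$ be a smooth time-dependent vector field, and set $V_j'=[V,X_j]$ and $V_j''=[V_j',X_j]$. Then
\begin{multline}\label{eq:fisher}
\frac12\frac d{ds}\|V\varphi_s\|^2\le\big\langle V\varphi_s,(\partial_sV+[V,X_0])\varphi_s\big\rangle\\
+\sum_{j\ge1}\Big(\|V_j'\varphi_s\|^2+\big\langle V\varphi_s,(V_j''+c_jV_j'-(Vc_j)X_j)\varphi_s\big\rangle\Big).
\end{multline}
\end{lem}

\begin{proof}
Let $f=\varphi_s^2$, $u=\log f$ and $w=Vu$. Integrals are taken against $\mu$, and sums over $j\ge1$. From $\partial_su=Lu+\sum(X_ju)^2$ we get
\[
\partial_sw=Lw+2\sum X_ju\,X_jw+G,\qquad G:=(\partial_sV)u+[V,L]u+2\sum X_ju\,V_j'u .
\]
Expanding the identity $\int L(fw^2)=0$ then yields
\[
\frac12\frac d{ds}\int fw^2=-\sum\int f(X_jw)^2+\int fwG .
\]
Since $L=X_0+\sum(X_j^2-c_jX_j)$, we have
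\[
[V,L]=[V,X_0]+\sum\big(2X_jV_j'+V_j''-(Vc_j)X_j-c_jV_j'\big).
\]
The terms of $\int fwG$ which contain $X_jV_j'u$ or $X_ju\,V'_ju$ combine into
\[
2\int w\,X_j(fV_j'u)=-2\int f\,X_jw\,V_j'u+2\int c_jfw\,V_j'u .
\]
We now use $-(X_jw)^2-2X_jw\,V_j'u\le(V_j'u)^2$. It remains to note that $f\,(Uu)(U'u)=4(U\varphi_s)(U'\varphi_s)$ for any vector fields $U,U'$.
\end{proof}

If $V$ and $\partial_sV$ are local at $x$, the right-hand side of \eqref{eq:fisher} has boundedly many non-zero terms, and they involve only derivatives near $x$. Take $V=E_{y,i}$, multiply by a weight $w_y>0$ and sum. If $w_y\le K'w_{y'}$ for all neighbours $y,y'$, Gronwall's lemma gives
\begin{equation}\label{eq:gron}
\sum_yw_y\|\nabla_y\varphi_s\|^2\le e^{C(K')s}\sum_yw_y\|\nabla_y\varphi\|^2 .
\end{equation}

For $Y$ local at $x$, let $\ZZ(Y)$ consist of $Y$, of the fields $[Y,X_j]$ and $[[Y,X_j],X_{j'}]$ with $j,j'\ge1$, and of the noise fields attached within distance $r'$ of $x$. Here $r'$ is structural and so large that $Y$ and $[Y,X_0]$ annihilate $c_j$ for all the other noise fields. Note that no commutator with the drift occurs in $\ZZ(Y)$.

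\begin{lem}\label{lem:taylor}
Let $Y$ be local at $x$, let $Z=[Y,X_0]$ and $\tau\in(0,1]$. Then
\[
\|(Y-\tau Z)\varphi_\tau\|\lesssim\sum_{U\in\ZZ(Y)}\|U\varphi\|+\tau^{3/2}\|\nabla\varphi\|_x .
\]
\end{lem}

\begin{proof}
Write $a=\sum_{U\in\ZZ(Y)}\|U\varphi\|$ and $N=\|\nabla\varphi\|_x$. We apply \eqref{eq:fisher} three times, on $[0,\tau]$. Each time we use that an inequality $(y^2)'\lesssim y\,b_*+b_{**}^2$, with $b_*,b_{**}$ constant, implies
\[
\sup_{[0,\tau]}y\lesssim y(0)+\tau b_*+\sqrt\tau\,b_{**}.
\]
By \eqref{eq:gron}, $\|U\varphi_s\|\lesssim N$ for every field $U$ local at $x$. So \eqref{eq:fisher} with $V=U\in\ZZ(Y)$ gives
\begin{equation}\label{eq:t1}
\|U\varphi_s\|\lesssim a+\sqrt\tau N .
\end{equation}
Next take $V=[Y,X_j]$ with $j\ge1$. The fields $V'_{j'}$ belong to $\ZZ(Y)$, so we may take $b_*=N$ and $b_{**}=a+\sqrt\tau N$. This gives
\begin{equation}\label{eq:t2}
\|[Y,X_j]\varphi_s\|\lesssim a+\tau N .
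\end{equation}
Finally take $V=Y-sZ$, for which $\partial_sV+[V,X_0]=-s[Z,X_0]$. By \eqref{eq:t2} we have $\|V_j'\varphi_s\|\lesssim a+\tau N$. By \eqref{eq:t1}, the norms of $V_j''\varphi_s$ and $(Vc_j)X_j\varphi_s$ are $\lesssim a+\sqrt\tau N$. We may thus take $b_*=a+\sqrt\tau N$ and $b_{**}=a+\tau N$, and the claim follows.
\end{proof}

\subsection{The two commutator steps}
Let $f>0$ be smooth and let $h_t=\sqrt{P_tf}$.

\begin{lem}\label{lem:steps}
Let $Y$ be local at $x$.
\begin{itemize}
\item[\bf(a)] If $j\ge1$ and $\delta\le\eta^3\le1$, then for every smooth $h>0$,
\[
\kappa_{[Y,X_j]}(\delta;h)\lesssim\kappa_Y(\delta/\eta;h)+\eta\|X_jh\|+\bom_x(\delta\eta;h).
\]
\item[\bf(b)] If $\delta\le\tau^{5/2}\le1$ and $t\ge\tau$, then
\[
\kappa_{[Y,X_0]}(\delta;h_t)\lesssim\sum_{t'\in\{t-\tau,\,t\}}\Big(\sum_{U\in\ZZ(Y)}\kappa_U(\delta/\tau;h_{t'})+\bom_x(\delta\sqrt\tau;h_{t'})\Big).
\]
\end{itemize}
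\end{lem}

\begin{proof}
\textbf{(a)} We may assume that $Z=[Y,X_j]$ is non-zero, so that $X_j$ is local at $x$. The push-forward $Y^\eta$ of $Y$ by $e^{\eta X_j}$ is local at $x$, and $Y^\eta=Y+\eta Z+O(\eta^2)$. Put $\delta'=\delta/\eta$.

For any smooth $\varphi$, the function $\psi=\varphi\circ e^{-\eta X_j}$ satisfies $\|Y^\eta\psi\|\lesssim\|Y\varphi\|$ and $\|h-\psi\|\lesssim\eta\|X_jh\|+\|h-\varphi\|$. Hence
\[
\kappa_{Y^\eta}(\delta';h)\lesssim\kappa_Y(\delta';h)+\eta\|X_jh\|.
\]
Apply Lemma~\ref{lem:reg} to the pair $Y,Y^\eta$ at the scales $\delta'$ and $\sigma=\delta\eta$, which satisfy $\delta'^2\le\sigma$. The resulting function $\varphi$ satisfies
\[
\delta\|Z\varphi\|\le\delta'\|Y^\eta\varphi\|+\delta'\|Y\varphi\|+C\delta'\eta^2\|\nabla\varphi\|_x .
\]
Since $\delta'\eta^2=\sigma$, this proves \textbf{(a)}.

\textbf{(b)} Put $Z=[Y,X_0]$, $\delta'=\delta/\tau$ and $\sigma=\delta\sqrt\tau=\delta'\tau^{3/2}$. Again $\delta'^2\le\sigma$. Let $\varphi>0$ be given by Lemma~\ref{lem:reg} for the function $h_{t-\tau}$ and the fields $\ZZ(Y)$, at the scales $\delta'$ and $\sigma$. We use $\varphi_\tau$ as an approximation of $h_t$. By \eqref{eq:hell} and Lemma~\ref{lem:taylor},
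\begin{align*}
\kappa_{Y-\tau Z}(\delta';h_t)&\le\|h_t-\varphi_\tau\|+\delta'\|(Y-\tau Z)\varphi_\tau\|\\
&\lesssim\|h_{t-\tau}-\varphi\|+\delta'\sum_{U\in\ZZ(Y)}\|U\varphi\|+\sigma\|\nabla\varphi\|_x\\
&\lesssim\sum_{U\in\ZZ(Y)}\kappa_U(\delta';h_{t-\tau})+\bom_x(\sigma;h_{t-\tau}).
\end{align*}
Now apply Lemma~\ref{lem:reg} to $h_t$ and the pair $Y$, $Y-\tau Z$, at the same scales. The resulting function $\psi$ satisfies $\delta\|Z\psi\|\le\delta'\|Y\psi\|+\delta'\|(Y-\tau Z)\psi\|$. This proves \textbf{(b)}.
\end{proof}

\subsection{Regularity from the entropy dissipation}\label{sec:sub}
Fix $T>0$. The entropy identity reads
\begin{equation}\label{eq:diss}
\DD^2:=\int_0^T\sum_{j\ge1}\|X_jh_t\|^2dt=\frac14\big(\Ent f-\Ent P_Tf\big).
\end{equation}

\begin{prop}\label{prop:sub}
Assume \textup{\textbf{(H)}} and let $\eps=2^{-7k}$. There are structural constants $C_0$ and $\delta_0\in(0,1]$, with $C_0\delta_0^\eps\le1$, such that for all $\delta\le\delta_0$ and $T\ge C_0\delta^\eps$,
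\[
\int_{C_0\delta^\eps}^T\sum_x\omega_x(\delta;h_t)^2\,dt\le C_0\,\delta^{2\eps}\,\DD^2 .
\]
\end{prop}

\begin{proof}
For a function $F(t,x)$ and $a\ge0$, let $\nn F_a^2=\int_a^T\sum_xF(t,x)^2dt$, with the value zero if $a\ge T$. We write $\omega(\delta)$ for the function $(t,x)\mapsto\omega_x(\delta;h_t)$, and similarly for $\bom(\delta)$.

A \emph{family} $\YY$ assigns to each site $x$ a set $\YY(x)$ of boundedly many fields local at $x$. Put $\kappa_\YY(\delta)(t,x)=\sum_{Y\in\YY(x)}\kappa_Y(\delta;h_t)$. For $e\in(0,1]$, we call $\YY$ \emph{$e$-controlled} if, for every $\theta$, there is a constant $C$, depending only on $\theta$ and the structural data, such that
\begin{equation}\label{eq:ctrl}
\nn{\kappa_\YY(\delta)}_{a+C\delta^e}\le C\big(\delta^e\DD+\nn{\bom(\delta^{1+e})}_a\big)\qquad\text{for all }\delta\in(0,1],\ a\ge0 .
\end{equation}
This property is preserved by unions and by decreasing $e$.

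\emph{Step 1. The family $\YY_k$ is $\eps$-controlled.} We have $\kappa_{X_j}(\delta;h)\le\delta\|X_jh\|$. So the noise fields attached within a bounded distance of $x$ form a $1$-controlled family.

Let $\YY$ be $e$-controlled, and put $\eta=\delta^{e/4}$. Then $\delta\le\eta^3$, and
\begin{equation}\label{eq:expo}
(\delta/\eta)^e\le\delta^{3e/4},\qquad(\delta/\eta)^{1+e}\le\delta^{1+e/2}.
\end{equation}
We combine Lemma~\ref{lem:steps}\,\textbf{(a)} with \eqref{eq:ctrl} at the scale $\delta/\eta$. This shows that the commutators of $\YY$ with the noise fields form an $e/4$-controlled family. Repeating the argument, the family $\bigcup_{Y\in\YY(x)}\ZZ(Y)$ is $e'$-controlled with $e'=e/16$.

Now use Lemma~\ref{lem:steps}\,\textbf{(b)} with $\tau=\delta^{e'/4}$, together with \eqref{eq:expo} for $e'$. Here $\delta\sqrt\tau=\delta^{1+e'/8}$, and the time shift only adds $\tau$ to the lower limit of integration. So the commutators of $\YY$ with $X_0$ form an $e'/8$-controlled family. Since $e'/8=2^{-7}e$, the claim follows by induction. The exponent $\eps$ does not depend on $\theta$.

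\emph{Step 2. A recursive inequality.} Apply Lemma~\ref{lem:reg} to $\YY_k(x)$ with $\sigma=\delta^2$. By \textbf{(H)} we get $\omega(\delta)\lesssim\kappa_{\YY_k}(\delta)+\bom(\delta^2)$. Hence
\begin{equation}\label{eq:rec}
\nn{\omega(\delta)}_{a+C\delta^\eps}\le C\big(\delta^\eps\DD+\nn{\bom(\delta^{1+\eps})}_a\big).
\end{equation}
We now fix $\alpha=\eps/2$ and $\theta=(2\Gamma)^{-1/\alpha}$, and we set
\[
b(\delta,a):=\sup_{\delta'\le\delta}\,\delta'^{-\alpha}\nn{\omega(\delta')}_a .
\]
Since $h_t$ is smooth, $b(1,0)$ is finite. We use only its finiteness. Spheres of radius $n$ have at most $\Gamma^n$ sites, so
\[
\nn{\bom(\sigma)}_a\le\sum_{n\ge0}\Gamma^n\nn{\omega(\sigma\theta^n)}_a\le2\sigma^\alpha\,b(\sigma,a).
\]
Inserting this in \eqref{eq:rec}, at every scale $\delta'\le\delta$, we obtain
\[
b(\delta,a+C\delta^\eps)\le C\delta^\alpha\DD+2C\delta^{\alpha\eps}\,b(\delta^{1+\eps},a).
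\]

\emph{Step 3. Iteration.} Take $\delta_0$ so small that $2C\delta_0^{\alpha\eps}\le\frac12$ and $\delta_0^\eps\le\frac12$. For $\delta\le\delta_0$, let $d_n=\delta^{(1+\eps)^n}$, so that $d_n\le2^{-n}\delta$. Let $a_n=C\sum_{i\ge n}d_i^\eps$. Then
\[
b(d_n,a_n)\le C\delta^\alpha\DD+\tfrac12\,b(d_{n+1},a_{n+1}).
\]
As $b(1,0)<\infty$, this gives $b(\delta,a_0)\le2C\delta^\alpha\DD$. Therefore $\nn{\omega(\delta)}_{a_0}\le2C\delta^\eps\DD$, and $a_0\lesssim\delta^\eps$. We conclude by decreasing $\delta_0$ if necessary.
\end{proof}

\section{Decay of the semigroup}\label{sec:decay}

For $A\subset\Lambda$, let $\E_A$ be the conditional expectation under $\mu$ given the coordinates outside $A$. Set
\[
\Ent_Af:=\Ent f-\Ent\E_Af=\int f\log\frac f{\E_Af}\,d\mu,\qquad\Var_A\varphi:=\|\varphi-\E_A\varphi\|^2 .
\]
We use three classical facts, for which see \cite{BGL}.
\begin{itemize}
\item \emph{Tensorisation.} For a product measure, the entropy is at most the sum of the averaged one-site entropies.
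\item \emph{Bounded perturbation.} Multiplying a measure by a density bounded above and below changes the entropy functional by a bounded factor.
\item \emph{Rothaus' inequality.} For a probability measure $\lambda$,
\[
\Ent_\lambda(u^2)\le\Ent_\lambda\big((u-\lambda(u))^2\big)+2\Var_\lambda u .
\]
\end{itemize}
Testing with a fixed function of one coordinate shows that $\rls,\rp\lesssim1$.

\subsection{Factorisation of the entropy}
Inequalities of the following type are known under high temperature or mixing assumptions \cite{CMT,CP}. We need one for a single measure, with a linear dependence on its logarithmic Sobolev constant. The proof is a sweeping argument in the spirit of \cite{SZ1}.

\begin{lem}\label{lem:AT}
For smooth $f>0$ and smooth $\varphi$,
\[
\rls\Ent f\lesssim\sum_x\Ent_xf,\qquad\rp\Var\varphi\lesssim\sum_x\Var_x\varphi .
\]
\end{lem}

\begin{proof}
Write $\Sigma(f)=\sum_x\Ent_xf$ and $I_y(f)=\int|\nabla_yf|^2/f\,d\mu$. Sites at distance greater than $2R$ do not interact. Split $\Lambda$ into boundedly many classes $\Lambda^1,\dots,\Lambda^p$, such that distinct sites of a class are at distance greater than $4R$. Let $B$ be one of the classes. We claim that
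\begin{equation}\label{eq:sweep}
\begin{gathered}
\Ent_Bf\le\Sigma(f),\qquad\Sigma(\E_Bf)\lesssim\Sigma(f),\\
I_y(\E_Bf)\lesssim I_y(f)+\sum_{|x-y|\le2R}\Ent_xf\quad\text{for all }y.
\end{gathered}
\end{equation}
The first inequality is tensorisation, since the coordinates in $B$ are conditionally independent.

For $y\in B$, both $\Ent_y\E_Bf$ and $I_y(\E_Bf)$ vanish. Let $y\notin B$. At most one site $x\in B$ is within distance $2R$ of $y$. If there is none, omit $x$ in what follows. Let $A=\{x,y\}$ and $B'=B\setminus\{x\}$. Then $\E_B=\E_{B'}\E_x$, and $\E_{B'}$ commutes with $\E_A$ and with $\nabla_y$. By Jensen's inequality,
\[
\Ent_y\E_Bf\le\Ent_A\E_{B'}\E_xf\le\Ent_A\E_xf\le\Ent_Af\lesssim\Ent_xf+\Ent_yf .
\]
The last step uses tensorisation and bounded perturbation on two sites. Summing over $y$ gives the second inequality in \eqref{eq:sweep}.

For the third, convexity gives $I_y(\E_Bf)\le I_y(\E_xf)$, and
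\[
\nabla_y\E_xf=\E_x\nabla_yf-\E_x\big[(f-\E_xf)\nabla_yH\big].
\]
Here $\nabla_yH$ is bounded. We apply the Cauchy--Schwarz inequality to the first term and Pinsker's inequality to the second. This gives $I_y(\E_xf)\lesssim I_y(f)+\Ent_xf$ and proves \eqref{eq:sweep}.

Let $\GG=\E_{\Lambda^p}\cdots\E_{\Lambda^1}$, and apply \eqref{eq:sweep} at each of the $p$ steps. Each $I_y$ vanishes just after the step at which the class of $y$ is averaged. Therefore
\[
\Ent f-\Ent\GG f+\sum_yI_y(\GG f)\lesssim\Sigma(f).
\]
The logarithmic Sobolev inequality for $\GG f$, with $\rls\lesssim1$, gives the first claim. Taking $f=1+\eta\varphi$ and letting $\eta\to0$ in the last display gives
\[
\Var\varphi-\Var\GG\varphi+\sum_y\|\nabla_y\GG\varphi\|^2\lesssim\sum_x\Var_x\varphi .
\]
The Poincar\'e inequality for $\GG\varphi$ gives the second claim.
\end{proof}

\subsection{One-site inequalities}
Let $\eps$, $C_0$ and $\delta_0$ be as in Proposition~\ref{prop:sub}, and set
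\[
\Theta_x(\delta;h):=\sum_{n\ge0}2^{n\eps}\,\omega_x(2^{-n}\delta;h)^2 .
\]
Applying the proposition at each scale $2^{-n}\delta$ and using \eqref{eq:diss}, we get
\begin{equation}\label{eq:Theta}
\int_{C_0\delta^\eps}^T\sum_x\Theta_x(\delta;h_t)\,dt\lesssim\delta^{2\eps}\Ent f,\qquad\delta\le\delta_0 .
\end{equation}

\begin{lem}\label{lem:one}
For smooth $h$ and $\delta\le1$,
\begin{gather*}
\Var_xh\lesssim\omega_x(\delta_0;h)^2,\qquad\Ent_x(h^2)\lesssim\Theta_x(\delta_0;h),\\
\Ent_x(h^2)\lesssim\log(2/\delta)\,\|h\|^2+\Theta_x(\delta;h).
\end{gather*}
\end{lem}

\begin{proof}
The first bound follows from \eqref{eq:spec} and the spectral gap of $M$.

For the other two, fix the coordinates other than $z_x$. Let $\lambda$ be the conditional law of $z_x$, and let $u$ be $h$ viewed as a function on $M$. Put $\alpha=\eps/2$, and choose $p>2$ with $H^\alpha(M)\subset L^p(M)$. Jensen's inequality gives
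\begin{equation}\label{eq:jensen}
\Ent_\lambda(u^2)\le\frac p{p-2}\,\|u\|_{L^2(\lambda)}^2\log\frac{\|u\|^2_{L^p(\lambda)}}{\|u\|_{L^2(\lambda)}^2}.
\end{equation}
We apply this to $u-\lambda(u)$ and use Rothaus' inequality. We get $\Ent_\lambda(u^2)\lesssim\|(-\Delta)^{\alpha/2}u\|^2_{L^2(M)}$. If instead we use $\log t\le\log(\delta^{-\eps})+\delta^\eps t$ in \eqref{eq:jensen}, we get
\[
\Ent_\lambda(u^2)\lesssim\log(2/\delta)\,\|u\|^2_{L^2(M)}+\delta^\eps\|(-\Delta)^{\alpha/2}u\|^2_{L^2(M)} .
\]
For an eigenvalue $\xi$ of $-\Delta$ we have
\[
\sum_{n\ge0}2^{n\eps}\min(1,4^{-n}\delta^2\xi)\gtrsim\min\big(\delta^2\xi,(\delta^2\xi)^\alpha\big).
\]
The right-hand side is at least $(\delta^2\xi)^\alpha-1$. When $\delta=\delta_0$ it is also $\gtrsim\xi^\alpha$, by the spectral gap of $M$. We conclude by integrating over the other coordinates and using \eqref{eq:spec}.
\end{proof}

\subsection{End of the proof of Theorem~\ref{th:main}}
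We work with smooth positive data. The general case follows by approximation and lower semicontinuity of the entropy.

\smallskip\noindent\emph{Proof of} \textbf{(i)}. The entropy is non-increasing in time. By Lemmas~\ref{lem:AT} and~\ref{lem:one} and by \eqref{eq:Theta}, for $T>1$,
\[
(T-1)\Ent f_T\le\int_1^T\Ent f_t\,dt\lesssim\frac1{\rls}\int_1^T\sum_x\Theta_x(\delta_0;h_t)\,dt\lesssim\frac1{\rls}\Ent f .
\]
Hence $\Ent f_T\le e^{-1}\Ent f$ for some $T\lesssim1/\rls$. Iterating gives \textbf{(i)}.

\smallskip\noindent\emph{Proof of} \textbf{(ii)}. Apply Proposition~\ref{prop:sub} to $f=1+\eta\varphi$ and let $\eta\to0$. Since $\omega_x$ is a seminorm which vanishes on constants, we get
\[
\int_1^T\sum_x\omega_x(\delta_0;P_t\varphi)^2dt\lesssim\Var\varphi .
\]
We conclude as above, with the variance parts of Lemmas~\ref{lem:AT} and~\ref{lem:one}.

\smallskip\noindent\emph{Proof of} \textbf{(iii)}. By \textbf{(i)}, it is enough to show that $\Ent f_1\lesssim|\Lambda|$ when $\int f\,d\mu=1$.

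We have $|\log(d\mu/dz)|\lesssim|\Lambda|$, and the one-site conditional densities of $\mu$ are bounded above and below. Tensorisation for the product measure $dz$ therefore gives
\[
\Ent f_t\le C|\Lambda|+\sum_x\Ent_xf_t .
\]
Let $\delta\le\delta_0$ and $\tau=C_0\delta^\eps$. We average over $t\in[\tau,2\tau]$, and use the last bound of Lemma~\ref{lem:one} together with \eqref{eq:Theta}. This gives
\[
\Ent f_{2\tau}\le C|\Lambda|\log(2/\delta)+C\delta^\eps\Ent f .
\]
Choose a structural $\delta_1\le\delta_0$ with $C\delta_1^\eps\le\frac12$, and so small that the times
\[
t_n:=2C_0\sum_{i\ge n}(2^{-i}\delta_1)^\eps
\]
satisfy $t_0\le1$. Starting from time $t_{n+1}$ with $\delta=2^{-n}\delta_1$, we obtain
\[
\Ent f_{t_n}\le C(n+1)|\Lambda|+\tfrac12\Ent f_{t_{n+1}} .
\]
Since $\Ent f<\infty$, iteration gives $\Ent f_1\le\Ent f_{t_0}\lesssim|\Lambda|$.

\smallskip\noindent\emph{Proof of} \textbf{(iv)}. By \eqref{eq:diss}, and by \eqref{eq:gron} with $w_y=1$,
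\[
\tfrac12\Ent f\le4\int_0^T\sum_j\|X_jh_t\|^2dt\lesssim e^{CT}\sum_y\|\nabla_y\sqrt f\|^2 .
\]
Hence $\rls\ge ce^{-CT}$.

Suppose that no site within distance $\ell$ of $x$ carries noise. Take for $f$ a fixed smooth, positive, non-constant function of $z_x$, so that $\Ent f\gtrsim1$. By \eqref{eq:gron} with $w_y=2^{|x-y|}$, we have $\sum_j\|X_jh_t\|^2\lesssim2^{-\ell}e^{Ct}$. The first inequality of the last display then gives $\ell\le C(1+T)$.

For the variance we argue in the same way, with \eqref{eq:diss} and \eqref{eq:gron} linearised around $f=1$. \qed

\subsection{Proof of Corollary~\ref{cor:inf}}
We define a finite system in $\Lambda_n=[-n,n]^d$. We freeze the boundary condition outside $\Lambda_n$, and we keep those $B_x$ and $X_j$ which involve only sites of $\Lambda_n$. Each retained $B_x$ preserves $\mu_n$. We then add the noise fields $E_{y,i}$ at all the sites $y$ within distance $\ell_0$ of the complement of $\Lambda_n$.

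Condition \textbf{(H)} is trivial at these sites. If $\ell_0$ is a large structural constant, the brackets used at the other sites are unchanged. So Theorem~\ref{th:main} applies uniformly in $n$. Let $Z^n$ be the corresponding diffusion. By \textbf{(iii)} and Pinsker's inequality, for $t\ge1$ and $n$ large,
\begin{equation}\label{eq:fin}
\sup_z|\E_zg(Z_t^n)-\mu_n(g)|\le C\|g\|_\infty\,n^{d/2}e^{-ct}.
\end{equation}

Embed $M$ in a Euclidean space. Then $Z$ and $Z^n$ solve It\^o equations with local, bounded, Lipschitz coefficients. These coefficients agree at all sites of $\Lambda_n$ farther than a bounded distance from its complement. Drive both processes with the same Brownian motions, from initial data which agree in $\Lambda_n$.

The quantities $u_x(t)=\E|Z_{t,x}-Z^n_{t,x}|^2$ are bounded. At the sites where the coefficients agree, It\^o's formula gives $u_x(t)\le C\int_0^t\sum_{|y-x|\le C}u_y(s)\,ds$. Gronwall's lemma for $\sum_xe^{-|x|}u_x$ yields
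\[
u_x(t)\le Cn^de^{|x|+Ct-n}.
\]
Take $n=\lceil C_1t\rceil$ with $C_1$ large, and combine this with \eqref{eq:fin}. We get $\sup_z|\E_zg(Z_t)-\mu_n(g)|\le C_ge^{-ct}$, with a new $c>0$.

An invariant measure $\mu_\infty$ exists by compactness. Integrating the last bound against it gives $|\mu_\infty(g)-\mu_n(g)|\le C_ge^{-ct}$. All the assertions follow. \qed

\section{The kinetic and spin equations with sparse thermostats}\label{sec:models}

\subsection{Generated fields}
Both models fit the setting of Section~\ref{sec:setting}, and in both each $B_x$ preserves $\mu$. For \eqref{eq:LL}, the field $B_x=\RR_x(F_x)$ is a rotation of $S_x$ which preserves $H$. The noise fields are $\RR_x(e_i)$, for $x\in\TT$ and $i=1,2,3$. For \eqref{eq:kin},
\[
B_x=-v_x\cdot\nabla_{q_x}+\frac1{m-1}\,\pi_x\nabla_{q_x}H\cdot\nabla_{v_x}.
\]
It preserves $\mu$ because $\dv_{v_x}(\pi_xa)=-(m-1)\,a\cdot v_x$ for a constant vector $a$. The noise fields are $Av_x\cdot\nabla_{v_x}$ for $x\in\TT$, where $A$ runs over the matrices $e_ie_j^T-e_je_i^T$ with $i<j$.

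Fix a site $x_0$ at which we want to check \textbf{(H)}. We call a field \emph{generated} if it is a sum of boundedly many terms $aY$, with $Y\in\YY_k(x_0)$ and $a$ a function local at $x_0$. Here $k$, $r$ and all the bounds may depend on $\ell$ and the parameters of the model, but not on $\Lambda$, $\TT$ or $x_0$.

By the Jacobi identity and the Leibniz rule, the bracket of two generated fields is generated, and so is the bracket of a generated field with $X_0$. Each such operation increases $k$ and the bounds in a controlled way, and we shall perform boundedly many of them.

We call a site $y$ \emph{reached} if all the $E_{y,i}$ are generated. In that case every local field tangent to the factor $y$ is generated. Our goal is to show that $x_0$ is reached.

\subsection{The kinetic equation}
Suppose that the fields $D_A=Av_x\cdot\nabla_{v_x}$ are generated. Up to a field acting on $v_x$ alone, $[D_A,X_0]$ equals $-Av_x\cdot\nabla_{q_x}$. A further bracket with $D_A$ gives $A^2v_x\cdot\nabla_{q_x}$. Now
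\[
\sum_AA^2=-(m-1)I,\qquad\sum_A(Av)(Av)^T=I-vv^T .
\]
Hence all the derivatives in $q_x$ are generated, and $x$ is reached. In particular the thermostatted sites near $x_0$ are reached.

Suppose next that $x$ and all its neighbours but one, $y$, are reached. Up to fields acting on reached sites,
\[
[\partial_{q_x^i},X_0]=-\frac1{m-1}\,\pi_y\,\partial_i\nabla W(q_y-q_x)\cdot\nabla_{v_y}.
\]
Further brackets with the derivatives in $q_x$ give $\pi_y\,\partial^\gamma\nabla W(q_y-q_x)\cdot\nabla_{v_y}$ for all $1\le|\gamma|\le l$. By \eqref{eq:ND}, every constant vector is a combination of the $\partial^\gamma\nabla W$ with smooth coefficients. So all the fields acting on $v_y$ are generated, and $y$ is reached.

\subsection{The Heisenberg model}
The thermostatted sites near $x_0$ are reached. Suppose that $x$ is reached. Let $\mathcal N$ be a set of neighbours of $x$ such that all the other neighbours are reached, and set
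\[
G(b):=\sum_{y\in\mathcal N}J_{xy}\RR_y(b).
\]
For a constant vector $a$, the bracket $[\RR_x(a),X_0]$ equals $G(a\times S_x)$ up to fields acting on reached sites. So $G(a\times S_x)$ is generated. Moreover
\[
\sum_i\big[\RR_x(e_i),G(e_i\times S_x)\big]=G\Big(\sum_ie_i\times(e_i\times S_x)\Big)=-2G(S_x).
\]
Since $a=(a\cdot S_x)S_x+(S_x\times a)\times S_x$, the field $G(a)$ is generated for every constant vector $a$.

If $\mathcal N$ has a single element, this site is reached. In general we use $[\RR_y(a),\RR_y(b)]=-\RR_y(a\times b)$. Iterated brackets of the fields $G(a)$ then give
\[
\sum_{y\in\mathcal N}J_{xy}^n\,\RR_y(a),\qquad1\le n\le|\mathcal N|,\quad a\in\R^3 .
\]
If the couplings are separated, the Vandermonde matrix $(J_{xy}^n)$ has a bounded inverse. So all the neighbours of $x$ are reached.

\subsection{End of the proof of Theorem~\ref{th:pde}}
In case \textbf{(2)}, the property of being reached passes from a site to all its neighbours. It therefore gets from $\TT$ to $x_0$ in at most $\ell$ steps.

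In case \textbf{(1)}, a site of the slice $x_1=i+1$ has only one neighbour outside the slices $x_1\in\{i,i+1\}$. So the property passes from two adjacent slices to the next one, in either direction. It gets to $x_0$ in at most $\ell$ steps, using only sites within a bounded distance of $x_0$.

This proves \textbf{(H)}. The final equivalence follows from case \textbf{(2)} and from parts \textbf{(i)} and \textbf{(iv)} of Theorem~\ref{th:main}. \qed

\end{document}
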